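\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\an}{{\mathrm{an}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\tr}{tr}

\newenvironment{Proof}{\par\noindent{\sc Proof:}}{\hspace*{\fill}\nobreak$\Box$\par\medskip}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Theorem}[Proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{Example}[Proposition]{Example}

\begin{document}

\title[Counting abelian varieties with everywhere good reduction]{Counting generic abelian varieties with everywhere good reduction over a number field}
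\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how the number of abelian varieties with everywhere good reduction over a fixed number field grows with the dimension. We construct a number field $K$ and a constant $\gamma>0$ such that, for infinitely many $g$, there are at least $\exp(\exp((\log g)^\gamma))$ principally polarized abelian varieties of dimension $g$ with everywhere good reduction over $K$, no two of which are geometrically isogenous. All of them have geometric endomorphism ring $\Z$, and their $2$-adic Galois images are open in $\GSp_{2g}$. Letting the field vary, we also give explicit Jacobians of dimension $g$ with everywhere good reduction and endomorphism ring $\Z$ over infinitely many fields of any degree $k\ge2$, provided that $(2g+1)^k\equiv1 \bmod 16$.
\end{abstract}

\maketitle

\section{Introduction}

Fontaine \cite{Fontaine} and Abrashkin proved that every nonzero abelian variety over $\Q$ has a prime of bad reduction. Over larger fields this fails, but abelian varieties with everywhere good reduction are scarce in all cases where they have been classified. For several fields of small discriminant there are none, and for several others they are all isogenous to powers of a single one; see \cite{BK} and the work of Schoof cited there.

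By Faltings' theorem \cite{Faltings}, a number field $K$ carries only finitely many principally polarized abelian varieties of a given dimension $g$ with everywhere good reduction. How large can this finite set be as $g$ grows? Products, twists of powers, and Weil restrictions along unramified extensions give examples of large dimension, but these decompose over $\overline K$. So the real question concerns absolutely simple varieties, and above all the generic ones, with $\End(A_{\overline K})=\Z$. Brumer and Kramer \cite[Question 2]{BK}, following Khare, even ask whether the absolutely simple ones might always be finite in number, all dimensions taken together.

Demb\'el\'e and Kumar \cite{DK} found simple abelian surfaces with real multiplication and everywhere good reduction over real quadratic fields. Demb\'el\'e \cite{Dembele} asked for a surface with no extra endomorphisms, and D\k{a}browski and Sadek \cite{DS} produced infinitely many, over varying quadratic fields. They also asked whether, for given $g,k\ge2$, some curve of genus $g$ has everywhere good reduction over some field of degree $k$.

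In this article we show that the finite sets of Faltings can be very large, even if only generic members are counted. We prove in Theorem \ref{thm:main} that over a suitable number field, and for infinitely many $g$, the generic principally polarized abelian varieties of dimension $g$ with everywhere good reduction fall into at least
\[
\exp\bigl(\exp((\log g)^\gamma)\bigr)
\]
geometric isogeny classes, where $\gamma>0$ is a constant. This function eventually exceeds $\exp((\log g)^c)$ for every $c$. The proof does not control the degree of the field. We complement it with Theorem \ref{thm:degree}, which answers the analogue for generic Jacobians of the question in \cite{DS} whenever $(2g+1)^k\equiv1\bmod16$. This covers every degree $k\ge2$ when $8\mid g$, and every dimension $g\ge2$ when $4\mid k$.

The starting point is an arithmetic surface with an infinite tower of \'etale covers, as constructed recently by Chenal \cite{Chenal} and by Keller and Pagano \cite{KP}. The Jacobians in this tower are neither simple nor of good reduction. We take Prym varieties of suitable double covers instead. A parity condition at the nodes removes all bad reduction, also above $2$, and it is inherited by the whole tower. A group-theoretic count gives a very large number of such covers. Finally, a monodromy computation shows that one choice of branch divisor makes all the Prym varieties generic and pairwise non-isogenous.

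\section{Preliminaries on semistable curves and Prym varieties}
\label{sec:prelim}

Curves over fields are smooth, projective and geometrically connected. Their models over Dedekind rings are projective and flat. We write $\Gal_F$ for the absolute Galois group of a field $F$.

Let $C$ be a curve over a number field $F$. After a finite extension of $F$, any given model of $C$ over $\OO_F$ is dominated by a regular semistable model \cite[\S2]{Liu}. A finite \'etale cover of a semistable model is semistable. If $C$ has a semistable model, then all isogeny factors of $\Jac(C)$ have semistable reduction. At a prime above $p$, the character group of the toric part of the reduction of $\Jac(C)$ is the first homology of the dual graph \cite[\S9.2]{BLR}. This graph is a deformation retract of the Berkovich curve $C^\an$ over $\C_p$; see \cite{BPR}. Thus the character group is $H_1(C^\an,\Z)$, compatibly with automorphisms of $C$.

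Let $E\to C$ be a double cover with $r>0$ branch points and involution $\iota$. Its \emph{Prym variety} is $(1-\iota)\Jac(E)$. It has dimension $g(C)-1+r/2$, and its rational homology is the $(-1)$-eigenspace $H_1(E,\Q)^-$. The degree of the polarization induced from $\Jac(E)$ is a power of $2$.

We use the following form of Rumely's local-global principle, due to Moret-Bailly \cite[Th\'eor\`eme 1.3]{MB}. No condition is imposed at the archimedean places.

\begin{Theorem}
\label{thm:MB}
Let $\cT\to\operatorname{Spec}\OO_F$ be smooth, separated, surjective and of finite type, with geometrically irreducible generic fibre. For each $v$ in a finite set $\Sigma$ of primes of $F$, let $\Omega_v\subset\cT(\OO_v)$ be a nonempty open set. Then there are a finite extension $K/F$, totally split at $\Sigma$, and a point of $\cT(\OO_K)$ whose image under every $F$-embedding $K\to F_v$, $v\in\Sigma$, lies in $\Omega_v$.
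\end{Theorem}

\section{Golod--Shafarevich towers}
\label{sec:GS}

In this section we construct the tower and count quadratic characters on its layers.

Let $G$ be a finitely generated pro-$2$ group, and put $d(G)=\dim H^1(G,\F_2)$. Let $I$ be the augmentation ideal of $\F_2[[G]]$, let $D_i=G\cap(1+I^i)$ be the Zassenhaus filtration, and set $c_i=\dim D_i/D_{i+1}$. Jennings' theorem states that
\begin{equation}\label{eq:jennings}
h_G(\tau):=\sum_{i\ge0}\dim(I^i/I^{i+1})\,\tau^i=\prod_{i\ge1}(1+\tau^i)^{c_i}.
\end{equation}
We call $G$ a \emph{Golod--Shafarevich group} if it has a presentation with $n$ generators and finitely many relations, the $j$-th lying in the term $D_{e_j}$ of the free group, such that
\[
P(\tau)=1-n\tau+\sum_j\tau^{e_j}
\]
is negative for some $\tau\in(0,1)$. For every such $\tau$ one has $h_G(\tau)=\infty$. We refer to \cite{Ershov} for these facts.

The next proposition is essentially the theorem of \cite{Chenal,KP}. Since we need the Golod--Shafarevich property itself, we include a proof. It follows Chenal's strategy. The device of adding deep relations is also used in \cite{HMR}.

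\begin{Proposition}
\label{prop:tower}
There are a number field $F$, a curve $C/F$ of genus at least $2$ with a regular semistable model $\cC/\OO_F$, an open subgroup $N$ of a Golod--Shafarevich pro-$2$ group, and a homomorphism $\pi_1(\cC)\to N$ which is surjective on $\pi_1(C_{\overline F})$.
\end{Proposition}

\begin{Proof}
Let $m$ be a large power of $2$. Consider the curve
\[
X:\ y^2=\prod_{i=1}^m(x-i)(x-i-4m)
\]
over $\Q$, of genus $n=m-1$. It has good reduction outside the set $S$ of primes up to $5m$. We fix a Weierstrass point $x_0$ as base point.

We first work over $\C_2$. The square roots of the functions $f_i=1-4m/(x-i)$ define an \'etale cover of $X$ with group $(\Z/2)^n$. Let $\xi\in X^\an$ be a non-classical point. If $|x-i|>|m|$ at $\xi$, then $|f_i-1|<|4|$, so $f_i$ is a square in the completed residue field $\mathcal H(\xi)$. The discs $|x-i|\le|m|$ are disjoint, so this applies to all $i$ with at most one exception. As $\prod f_i$ is a square on $X$, every $f_i$ is a square in $\mathcal H(\xi)$. Our cover therefore splits at every point, and is a topological covering of $X^\an$. Hence the dual graph of the semistable reduction at $2$ has first Betti number $n$. Specialization gives a surjection
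\[
\mathrm{sp}:\Pi\longrightarrow F_n
\]
from the maximal pro-$2$ quotient $\Pi$ of $\pi_1(X_{\overline\Q},x_0)$ onto a free pro-$2$ group of rank $n$.

The group $\Gal_\Q$ acts on $\Pi$, and trivially on its Frattini quotient $\Jac(X)[2]$. So it acts through a pro-$2$ group. This group is unramified at the primes outside $S$, hence is generated by $|S|+1$ elements $\sigma_a$. Let $x_1,\dots,x_{2n}$ generate $\Pi$, and let $G'$ be the quotient of $F_n$ by the relations $\mathrm{sp}(\sigma_a(x_j)x_j^{-1})\in D_2$. For this presentation
\[
P(2/n)=-1+8(|S|+1)/n,
\]
which is negative for large $m$ because $|S|=o(m)$. The map $\Pi\to G'$ is $\Gal_\Q$-invariant. It thus extends to a homomorphism $\phi:\pi_1(X)\to G'$ which is trivial on the section of $\Gal_\Q$ given by $x_0$.

Choose a number field over which the minimal regular model $\mathcal X$ of $X$ is semistable. Let $R$ be its strictly henselian local ring at a prime above $2$ or outside $S$. On the geometric fundamental group, $\phi$ factors through $\pi_1(\mathcal X_R)$, which is the fundamental group of the special fibre. Above $2$ this holds by construction and Galois invariance; outside $S$ it is Grothendieck's specialization theorem. The section $x_0$ over $\operatorname{Frac}R$ has trivial image both in $G'$ and in $\pi_1(\mathcal X_R)$. Therefore $\phi$ is unramified on $\mathcal X_R$.

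There remain finitely many components of fibres, all in odd characteristic. The inertia group in $G'$ of each is procyclic; let $t_1,\dots,t_l$ be generators. Let $G$ be the quotient of $G'$ by the relations $t_j^{2^e}$. They lie in $D_{2^e}$, so $G$ is Golod--Shafarevich for large $e$.

By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the inertia group in $G$ at a smooth point of one of these fibres is conjugate to some $\langle t_j\rangle$. At each of the finitely many nodes it is abelian and generated by two such conjugates. So the inertia groups at all points of $\mathcal X$ form finitely many conjugacy classes of finite subgroups. Choose an open normal subgroup $N\subset G$ meeting them trivially. Let $\mathcal Y$ be the normalization of $\mathcal X$ in the cover corresponding to $N$. The higher layers of the tower are \'etale over $\mathcal Y$, so $\phi$ induces $\pi_1(\mathcal Y)\to N$. We take for $\cC$ a regular semistable model dominating $\mathcal Y$ over a finite extension.
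\end{Proof}

Let $H$ be an open normal subgroup of $N$. We call a character $\psi:H\to\{\pm1\}$ \emph{regular} if its stabilizer in $N/H$ is trivial. By Clifford theory, the rational representation $\Ind_H^N\psi$ is then absolutely irreducible, and it determines the $N$-orbit of $\psi$.

The inequality \eqref{eq:schreier} below is a weighted Schreier formula. Estimates of this kind, and their consequences for subgroup growth, appear in \cite{Ershov2} and its appendices by Jaikin-Zapirain.

\begin{Proposition}
\label{prop:count}
Let $N$ be an open subgroup of a Golod--Shafarevich pro-$2$ group $G$. There is $\gamma>0$ such that, for infinitely many integers $k$, some open normal subgroup of $N$ of index at most $2^k$ has at least $\exp(\exp((2k)^\gamma))$ orbits of regular characters.
\end{Proposition}

\begin{Proof}
We first show that for $H$ open and normal in $G$, and $0<\tau<1$,
\begin{equation}\label{eq:schreier}
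d(H)\ge-P(\tau)\,h_{G/H}(\tau).
\end{equation}
For a finite-dimensional space with a finite filtration $V=V_0\supset V_1\supset\cdots\supset 0$, put
\[
w(V)=\sum_{i\ge0}\tau^i\dim(V_i/V_{i+1})=(1-\tau)\sum_{i\ge0}\tau^i\dim(V/V_{i+1}).
\]
Then $w(V)\le\dim V$, and $w$ is additive for a subspace and its quotient with the induced filtrations. The second expression shows that a surjection preserving filtrations cannot increase $w$.

Filter $\Lambda=\F_2[G/H]$ by the powers of its augmentation ideal $J$, so that $w(\Lambda)=h:=h_{G/H}(\tau)$. Fox calculus gives a filtered complex
\[
\bigoplus_j\Lambda(e_j)\longrightarrow\Lambda(1)^n\longrightarrow\Lambda
\]
with middle homology $H_1(H,\F_2)$. Here $\Lambda(e)$ is $\Lambda$ with its generator placed in degree $e$. The second map has image $J$, and the quotient filtration is the filtration by powers of $J$. So its kernel has weight $n\tau h-(h-1)$. The image of the first map has weight at most $h\sum_j\tau^{e_j}$. Subtracting gives \eqref{eq:schreier}.

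Now choose $\tau_0<\tau_1$ in $(0,1)$ at which $P$ is negative. As $h_G(\tau_0)=\infty$, formula \eqref{eq:jennings} shows that $c_i\ge\tau_0^{-i}/i^2$ for infinitely many $i$. For such an $i$, large enough, the subgroup $H=D_{i+1}$ lies in $N$. Its index is at most $2^k$ with $k=n^{i+1}$, since $c_j\le n^j$. By \eqref{eq:jennings} and \eqref{eq:schreier},
\[
\log d(H)\ge\log|P(\tau_1)|+\frac{(\tau_1/\tau_0)^i}{2i^2}\ge k^{2\gamma}
\]
for a suitable $\gamma>0$ independent of $i$.

It remains to enlarge $H$ so that most of its characters are regular. Put $V=H^1(H,\F_2)$. Call $q\in N/H$ \emph{small} if its fixed space $V^q$ has codimension at most $k+1$. The small elements generate a normal subgroup $Z=H'/H$. Since $|Z|\le2^k$, at most $k$ of them suffice to generate it, so $V^Z$ has codimension at most $k(k+1)$. A power-commutator presentation of $Z$ shows that $\dim H^2(Z,\F_2)\le k(k+1)/2$. The exact sequence
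\[
H^1(H',\F_2)\longrightarrow V^Z\longrightarrow H^2(Z,\F_2)
\]
now gives $d(H')\ge d(H)-2k(k+1)$.

We replace $H$ by $H'$ and repeat. After at most $k$ steps the only small element is the identity, and
\[
d(H)\ge\exp(k^{2\gamma})-2k^2(k+1).
\]
At most $2^k\cdot2^{-k-2}|V|$ characters are then not regular. Hence there are at least $2^{d(H)-k-1}$ regular orbits, which exceeds the required number for large $k$.
\end{Proof}

\section{Good reduction of Prym varieties}
\label{sec:good}

In this section we give a criterion for potential good reduction, and we define the families to which it will be applied.

Let $\cC$ be a semistable model. We call an effective vertical Cartier divisor $\Theta$ \emph{odd} if at each node there are \'etale local coordinates in which $\cC$ is $xy=c$, with $c$ a constant, and $\Theta$ is $x=0$. This property is preserved by extension of the base and by \'etale pullback.

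In odd residue characteristic the following criterion amounts to Beauville's condition $(*)$ in \cite{Beauville}. In residue characteristic $2$ it is close to a theorem of Raynaud \cite{Raynaud}. Our proof treats all primes together, using Dwork's transfer argument.

\begin{Proposition}
\label{prop:good}
Let $\cC$ be a semistable model of a curve $C$ over a number field. Let $\Theta$ be an odd divisor and $\cM$ a line bundle on $\cC$. Let $s$ be a section of $\cM^2(-\Theta)$ whose zero scheme $\mathcal B$ is nonempty, and finite \'etale over the base. Then the Prym variety of the double cover $E:z^2=s$ of $C$ has potential good reduction at every prime.
\end{Proposition}

\begin{Proof}
We work over $\C_p$. The involution $\iota$ acts as $-1$ on the Prym variety. By \S\ref{sec:prelim} it suffices to show that $\iota$ acts trivially on $H_1(E^\an,\Z)$. We show that it fixes every simple closed curve in $E^\an$ pointwise.

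Let $U\subset C^\an$ be the open set of points with two preimages. The divisor $\mathcal B$ avoids the nodes, since a Cartier divisor through a node has length at least $2$ there. Let $\Sigma\subset C^\an$ be the union of the dual graph and the rays leading to the branch points. Its complement is a disjoint union of open discs containing no branch point.

We claim that $U\cap\Sigma=\emptyset$. On the annulus reducing to a node, and on the residue disc of a branch point, the cover has an equation $z^2=axu$. Here $a$ is a constant, $x$ is the coordinate, and $u$ is a unit of the completed local ring of the model. At a type $2$ point in the interior of the corresponding edge or ray, the reduction of $u$ is constant, while a constant multiple of $x$ reduces to a generator of the rational residue field. So $axu$ is not a square there. These points are dense in $\Sigma$, which proves the claim.

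Suppose that $\iota$ moves a point of a simple closed curve. Then it moves a type $2$ point $\eta$ of that curve. The image $\xi$ of $\eta$ lies in $U$, hence in one of the discs above. As $U$ is open, this disc contains a closed disc $|T|\le1$ whose Gauss point $\xi'$ lies in $U$, and such that $\xi$ lies in $|T|<1$. Over the closed disc the cover is $z^2=f$ with $f$ invertible, and $f=w^2$ for some $w\in\mathcal H(\xi')$. Write
\[
\sqrt{f(T+Y)/f(T)}=\sum_{j\ge0}g_j(T)\,Y^j,
\]
where $g_0=1$ and the $g_j$ are analytic on the closed disc. In $\mathcal H(\xi')$ one has $g_j=w^{(j)}/(j!\,w)$. The operators $\frac1{j!}(d/dT)^j$ do not increase the Gauss norm, so $|g_j(0)|\le|g_j(\xi')|\le1$. Thus $\sqrt f$ converges on $|T|<1$, and the cover splits over this open disc. So $\eta$ lies in an open disc of $E^\an$. This is a contradiction, as no simple closed curve meets an open disc.
\end{Proof}

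From now until the end of \S\ref{sec:main} we fix $F$, $\cC$ and $N$ as in Proposition \ref{prop:tower}. We replace $F$ by a quadratic extension ramified at all primes with singular fibre, and we blow up the nodes. The new model, still called $\cC$, is regular and semistable. At each of its nodes exactly one branch is exceptional. So the sum $\Theta$ of the exceptional curves is an odd divisor.

Let $\cM$ be a power of an ample line bundle, so large that $\mathcal L=\cM^2(-\Theta)$ is very ample with vanishing $H^1$ on each fibre, and has degree $r\ge2g(C)+5$. In the vector bundle over $\OO_F$ of sections of $\mathcal L$, let $\cT$ be the open subscheme of sections with finite \'etale zero scheme. The fibres of $\cC$ are reduced, so by Bertini's theorem $\cT$ surjects onto $\operatorname{Spec}\OO_F$. Let $T=\cT_F$, and for $s\in T$ let $D_s\to C$ be the double cover $z^2=s$.

For $H$ open in $N$, let $\cC_H\to\cC$ be the corresponding \'etale cover, with generic fibre $C_H$. Suppose that $H$ is normal and $\psi$ is a regular character of $H$. The \'etale double cover $\cC_{\ker\psi}\to\cC_H$ determines a line bundle $\mathcal N_\psi$ on $\cC_H$, whose square is trivialized by the discriminant. Viewing $s$ as a section of $(\cM\otimes\mathcal N_\psi)^2(-\Theta)$, we get a double cover
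\[
E_{\psi,s}\longrightarrow C_H,\qquad z^2=s.
\]
The curve $E_{\psi,s}$ is the quotient of $D_s\times_CC_{\ker\psi}$ by the product of the two involutions. Let $A_{\psi,s}$ be the Prym variety of $E_{\psi,s}\to C_H$. These varieties form an abelian scheme $A_\psi$ over $T$ of relative dimension
\begin{equation}\label{eq:dim}
g_0\,[N:H],\qquad\text{where } g_0=g(C)-1+r/2.
\end{equation}

\section{Monodromy of the Prym varieties}
\label{sec:monodromy}

In this section we work over $\C$ and compute the monodromy of $A_\psi$. Related results are in \cite{Katz,LLS}. In our situation the genus of $C$ and the number of branch points are fixed, while the local system $\Ind_H^N\psi$ is unramified and of arbitrarily large rank.

Fix $s\in T(\C)$ with zero set $B\subset C$. By an \emph{arc} we mean an embedded interval in $C$ which meets $B$ exactly in its two endpoints. Let $\Conf_r$ be the space of $r$-element subsets of $C$. The following fact goes back to Dolgachev and Libgober \cite{DL}.

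\begin{Proposition}
\label{prop:braid}
The image of $\pi_1(T(\C),s)$ in the braid group $\pi_1(\Conf_r,B)$ contains the half twist along every arc.
\end{Proposition}

\begin{Proof}
As $T(\C)$ is connected, we may assume that $s$ is general. Let $\mathcal P$ be the space of pairs $(B',\varphi)$, where $B'\in\Conf_r$ and $\varphi:C\to\mathbb P^1$ has polar divisor $B'$, simple ramification and distinct critical values. It is Zariski open in the vector bundle over $\Conf_r$ with fibres $H^0(C,\OO(B'))$. A Lefschetz pencil provides a point $(B,\varphi)\in\mathcal P$. In particular $\mathcal P$ is nonempty, and $\pi_1(\mathcal P)\to\pi_1(\Conf_r)$ is onto.

Moving the fibre of $\varphi$ over the regular values defines a subgroup of $\pi_1(\Conf_r,B)$. This subgroup varies locally constantly with the point of $\mathcal P$, so it is normal. It contains a half twist. All half twists are conjugate, since an isotopy of $C$ carries any arc to any other, and the remaining points to the remaining points. So it contains them all. Finally, the fibres of $\varphi$ lie in the linear system of $B$, and $T(\C)$ is a $\C^\times$-bundle over the reduced members of this system.
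\end{Proof}

Fix a regular character $\psi$, and put $V=H_1(E_{\psi,s},\Q)^-$. Let $W$ be the local system on $C$ attached to $\rho=\Ind_H^N\psi$. Its stalk at $x$ is spanned by the points of $C_{\ker\psi}$ above $x$, where the two points above a point of $C_H$ are opposite vectors. Choosing one from each pair gives an orthonormal basis $(w_j)$ for a monodromy-invariant inner product.

The preimage of an arc $\alpha$ in $D_s$ is a circle, which we orient. Together with a lift of $\alpha$ to $C_{\ker\psi}$, it gives a circle in $D_s\times_CC_{\ker\psi}$, and hence in $E_{\psi,s}$. This defines a linear map
\[
H^0(\alpha,W)\longrightarrow V,\qquad w\longmapsto\alpha(w).
\]
Its image $V_\alpha$ is isotropic, and $V_\alpha\perp V_\beta$ if $\alpha$ and $\beta$ are disjoint. If $\alpha\cap\beta$ is a single common endpoint, then
\begin{equation}\label{eq:pairing}
\langle\alpha(w),\beta(w')\rangle=\pm(w,w').
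\end{equation}
The sign is the intersection number of the two circles in $D_s$, so it does not depend on $\psi$, $w$ or $w'$. We define a square-zero endomorphism of $V$ by
\[
q_\alpha(v)=\sum_j\langle v,\alpha(w_j)\rangle\,\alpha(w_j).
\]
Take a loop in $T(\C)$ inducing the half twist along $\alpha$. Up to $\iota$, it acts on $E_{\psi,s}$ as the product of the Dehn twists about the disjoint circles $\alpha(w_j)$. So its square acts on $V$ as $1\pm2q_\alpha$, for all $\psi$ simultaneously and with the same sign.

\begin{Theorem}
\label{thm:monodromy}
Let $\psi$ and $\psi'$ be regular characters of $H$.
\begin{itemize}
\item[a)] The operators $q_\alpha$ generate the Lie algebra $\mathfrak{sp}(V)$.
\item[b)] Suppose that, over some extension of $\Q$, an isomorphism between the spaces attached to $\psi$ and $\psi'$ commutes with all the $q_\alpha$. Then $\psi$ and $\psi'$ lie in the same $N$-orbit.
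\end{itemize}
\end{Theorem}

\begin{Proof}
We identify $\mathfrak{sp}(V)$ with $\operatorname{Sym}^2V$ under the bracket
\[
\{ab,cd\}=\langle a,c\rangle bd+\langle a,d\rangle bc+\langle b,c\rangle ad+\langle b,d\rangle ac.
\]
Up to a fixed scalar, which we ignore, $q_\alpha=\sum_j\alpha(w_j)^2$. Let $\mathfrak g$ be the Lie algebra generated by these elements.

Let $\alpha,\beta$ be disjoint arcs, and fix an endpoint of each. Let $\delta$ be an arc joining these endpoints and otherwise disjoint from $\alpha\cup\beta$. We trivialize $W$ on $\alpha\cup\delta\cup\beta$. By \eqref{eq:pairing},
\[
\{q_\alpha,\{q_\beta,q_\delta\}\}=\pm8\sum_j\alpha(w_j)\beta(w_j).
\]
Every homotopy class of paths in the closed surface $C$ between the two endpoints contains such an arc. Indeed, $\pi_1(C\setminus\beta)$ surjects onto $\pi_1(C)$, so one can drag $\alpha$ around a suitable loop by an isotopy fixing $\beta$, and then push the image of $\delta$ off the other points of $B$. It follows that
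\[
\sum_j\alpha(\rho(x)w_j)\,\beta(w_j)\in\mathfrak g\qquad\text{for all }x\in N.
\]
Since $\rho$ is absolutely irreducible, the $\rho(x)$ span the full matrix algebra. Hence $V_\alpha V_\beta\subset\mathfrak g$ for any two disjoint arcs.

Given an arc $\beta$, choose arcs $\alpha,\alpha'$ disjoint from it and meeting in a single common endpoint. This is possible because $r\ge5$. For $u\in V_\beta$ we get
\[
\{\alpha(w_1)u,\ \alpha'(w_1)u\}=\pm u^2\in\mathfrak g.
\]

Now fix two points $b,b'\in B$. Choose $4g(C)$ arcs from $b$ to $b'$ cutting $C$ into discs, and one arc from $b$ to each other point of $B$, all with disjoint interiors. Their preimage is the $1$-skeleton of a cell decomposition of $E_{\psi,s}$. Applying $1-\iota$ to cellular cycles, we see that the corresponding spaces $V_\beta$ span $V$.

Let $\Delta$ be the set of nonzero vectors in these spaces, and join $u,v\in\Delta$ when $\langle u,v\rangle\ne0$. One of our arcs meets each of the others only in $b$, so by \eqref{eq:pairing} this graph is connected. The identities
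\[
\{u^2,v^2\}=4\langle u,v\rangle uv,\qquad
\{uv,v'^2\}=2\langle v,v'\rangle uv'+2\langle u,v'\rangle vv'
\]
show, by induction on the distance, that $uv\in\mathfrak g$ for all $u,v\in\Delta$. This proves a).

For b), let $\delta,\delta'$ be two arcs joining $\alpha$ to $\beta$ as above, and let $x\in N$ be the class of the loop that they form. By \eqref{eq:pairing},
\[
\tr(q_\alpha q_\delta q_\beta q_{\delta'})=\pm\tr\rho(x),
\]
with a sign independent of $\psi$. These elements $x$ are dense in $N$. So $\Ind_H^N\psi$ and $\Ind_H^N\psi'$ have the same character, and the two orbits agree.
\end{Proof}

\section{Abelian varieties with everywhere good reduction over a fixed field}
\label{sec:main}

In this section we specialize all the families $A_\psi$ at one integral point. A Frattini argument of Serre \cite[\S10.6]{SerreMW} reduces the infinitely many conditions on this point to finitely many.

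\begin{Theorem}
\label{thm:main}
There are a number field $K$ and a constant $\gamma>0$ with the following property. For infinitely many $g$, there exist at least $\exp(\exp((\log g)^\gamma))$ principally polarized abelian varieties $A/K$ of dimension $g$, pairwise non-isogenous over $\overline K$, such that
\begin{itemize}
\item[a)] $A$ has everywhere good reduction over $K$;
\item[b)] the image of $\Gal_K$ on the $2$-adic Tate module of $A$ is open in $\GSp_{2g}(\Z_2)$. In particular, $\End(A_{\overline K})=\Z$.
\end{itemize}
\end{Theorem}

\begin{Proof}
Let $\Gamma$ be the image of the arithmetic fundamental group $\pi_1(T)$ acting on the product of the $2$-adic Tate modules of all the $A_\psi$, for all $H$ and all regular $\psi$.

The group $\Gamma$ has an open pro-$2$ subgroup. Indeed, since $N$ is a pro-$2$ group, the direct image of $\F_2$ under $C_{\ker\psi}\to C$ is an iterated extension of constant sheaves. So every composition factor of the $\pi_1(T)$-module $H^1(D_s\times_CC_{\ker\psi},\F_2)$ occurs in $H^1(D_s,\F_2)$. The open subgroup acting trivially on the latter acts on all our Tate modules through a pro-$2$ group.

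The group $\Gamma$ is also topologically finitely generated. It is generated by the image of the finitely generated group $\pi_1(T(\C))$, together with the image of $\Gal_F$ at a point $s_0\in T(F)$. All the $A_{\psi,s_0}$ have good reduction outside one finite set of primes. A virtually pro-$2$ quotient of $\Gal_F$ which is unramified outside a finite set is finitely generated, by Hermite's theorem.

These two properties imply that the Frattini subgroup $\Phi$ of $\Gamma$ is open \cite[\S10.6]{SerreMW}. The cover of $T$ with group $\Gamma/\Phi$ extends to an \'etale cover of $\cT$ away from finitely many primes. By the Chebotarev theorem for schemes \cite[Ch.~9]{SerreN}, each conjugacy class of $\Gamma/\Phi$ is the Frobenius class of a point of $\cT$ over the residue field of $v$, for infinitely many primes $v$ of $F$. We choose a different $v$ for each class, and let $\Omega_v\subset\cT(\OO_v)$ be the set of lifts of the chosen point.

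Theorem \ref{thm:MB} gives a number field $K$ and a point $s\in\cT(\OO_K)$ such that the image of $\Gal_K$ meets every conjugacy class of $\Gamma/\Phi$. No proper subgroup of a finite group does so. Hence $\Gal_K$ surjects onto $\Gamma/\Phi$, and therefore onto $\Gamma$.

We now make one further finite extension of $K$, independent of $\psi$, to arrange two things. The image of $\Gal_K$ is an open pro-$2$ subgroup of $\Gamma$, and $D_s$ has a semistable model $\mathcal D$ over $\OO_K$ which maps to $\cC$.

\emph{Reduction.} The model $\mathcal D\times_\cC\cC_{\ker\psi}$ is \'etale over $\mathcal D$, hence semistable. The variety $A_{\psi,s}$ is an isogeny factor of the Jacobian of its generic fibre, so it has semistable reduction over $K$. It also has potential good reduction, by Proposition \ref{prop:good} applied to $\cC_H$ and $\cM\otimes\mathcal N_\psi$. Therefore it has everywhere good reduction over $K$.

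\emph{Galois image.} Every element of $\pi_1(T(\C))$ has a positive power whose image in $\Gamma$ comes from $\Gal_K$. So the Lie algebra of the $2$-adic Galois image of $A_{\psi,s}$ contains every $q_\alpha$. By Theorem \ref{thm:monodromy} a), it contains the whole symplectic Lie algebra. The multiplier is the cyclotomic character, so the image is open in the group of symplectic similitudes. An endomorphism over $\overline K$ commutes with an open subgroup of this group, hence is an integer.

\emph{Isogenies.} In the same way, an isogeny $A_{\psi,s}\to A_{\psi',s}$ over $\overline K$ commutes with every $q_\alpha$. By Theorem \ref{thm:monodromy} b), different orbits of regular characters of $H$ give non-isogenous varieties.

\emph{Polarization.} The variety $A_{\psi,s}$ has a polarization of $2$-power degree. If its kernel is nontrivial, then it contains a $K$-rational point of order $2$, because $\Gal_K$ acts through a $2$-group. This point generates an isotropic subgroup, so the polarization descends to the quotient \cite[\S23]{Mumford}. Repeating this, we reach a principally polarized variety which is $K$-isogenous to $A_{\psi,s}$. The properties above are unchanged by isogeny.

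Finally, take $k$ and $H$ as in Proposition \ref{prop:count}. By \eqref{eq:dim} we obtain at least $\exp(\exp((2k)^\gamma))$ varieties, all of dimension $g=g_0[N:H]$. For large $k$ one has $\log g\le2k$, which gives the stated bound. Infinitely many values of $g$ occur, since $N$ has only finitely many open subgroups of each index.
\end{Proof}

\section{An infinite family of Jacobians in every degree}
\label{sec:degree}

In this section we let the field vary and prescribe its degree. As in \S\ref{sec:good}, we arrange that branch points collide only in odd numbers, but now the equations are explicit.

Let $g\ge2$, and set
\[
n=2g+1,\qquad M=4(n-1),\qquad a=n^n,\qquad b=M^{2n-1}.
\]
Let $n^*=\pm n$ be congruent to $1$ modulo $4$. For $t\ne0,1$ we consider the curve of genus $g$
\[
C_t:\ y^2=n^*(n-1)\,t\,(1-x)f_t(x),\qquad f_t(x)=x^n-t(nx-n+1).
\]

\begin{Proposition}
\label{prop:explicit}
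Let $K$ be a number field, and let $u\in\OO_K$ be coprime to $ab$. Suppose that $(u)$ is the $n$-th power of an ideal and that $(a-bu)$ is the fourth power of an ideal. Put $t=bu/a$. Then $\Jac(C_t)$ has everywhere good reduction over $K$.
\end{Proposition}

\begin{Proof}
Let $\mathfrak p$ be a prime of $K$, with valuation $\nu$ and uniformiser $\pi$. The letters $c,c'$ denote nonzero elements of the residue field.

If $\mathfrak p\mid n$, put $x=X/n$ and $y=Y/n^n$. The reduction is $Y^2=cX(X^n-buX-bu)$. The right side is separable, so this curve has genus $g$.

If $\mathfrak p\mid M$, put $x=M^2X$ and $y=(n-1)tY$. The equation becomes
\[
Y^2=n^*(1-M^2X)\bigl(1-4nMX+4(a/u)X^n\bigr).
\]
For odd $\mathfrak p$ it reduces to $Y^2=c(1+c'X^n)$. For $\mathfrak p\mid2$, the substitution $Y=1+2Z$ gives the reduction $Z^2+Z=cX^n+(n^*-1)/4$. Both curves have genus $g$.

Now let $\mathfrak p\nmid ab$. Modulo $\mathfrak p$, the polynomial $f_t$ is separable and $f_t(1)\ne0$, unless $t\equiv0$ or $t\equiv1$. If $\nu(t)=nj>0$, put $x=\pi^jX$ and $y=tY$. The reduction is again $Y^2=c(1+c'X^n)$. In all the cases so far, $C_t$ itself has good reduction.

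It remains to treat $\nu(1-t)=4j>0$. Then $f_t\equiv(x-1)^2h(x)$, where $h$ is separable and $h(1)=\binom n2\ne0$. So the reduction of the given equation has geometric genus $g-1$. The substitution $x=1+\pi^{2j}X$, $y=\pi^{3j}Y$ gives a second reduction $Y^2=cX(X^2+c')$, of genus $1$. Both occur as components of the special fibre of a regular model. Since $C_t$ has a rational point, the special fibre of the N\'eron model of $\Jac(C_t)$ has abelian rank $g$ \cite[\S\S9.2, 9.5]{BLR}.
\end{Proof}

We find such elements $u$ by prescribing their norms, as Yamamoto \cite{Yamamoto} did to construct ideal classes of quadratic fields.

\begin{Theorem}
\label{thm:degree}
Let $g,k\ge2$ satisfy $(2g+1)^k\equiv1\bmod16$. Then there are infinitely many number fields $K$ of degree $k$ with an element $t\in K$ such that $\Jac(C_t)$ has everywhere good reduction over $K$ and geometric endomorphism ring $\Z$.
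\end{Theorem}

\begin{Proof}
We take for $u$ a root of an integer polynomial
\[
\Phi(U)=U^k+c_{k-1}U^{k-1}+\dots+c_0,\qquad c_0=w_0^n,\quad b^k\Phi(a/b)=w_1^4.
\]
Choose $i\ge0$ with $ni+(2n-1)k\equiv0\bmod4$. Choose $w_0\equiv M^i\bmod a$ coprime to $30ab$, and any integers $c_2,\dots,c_{k-1}$. With $c_k=1$, put
\[
R=\sum_{j\ne1}c_ja^jb^{k-j},\qquad R'=\sum_{j\ne1}(j-1)c_ja^jb^{k-j}.
\]
The integer $R'$ is coprime to $a$, hence nonzero. Modulo $a$ we have $R\equiv c_0b^k$, which is the fourth power of a unit. Modulo $b$ we have $R\equiv n^{nk}$, so $R\equiv1$ modulo $16$ and modulo each prime divisor of $b$. Hence $R$ is the fourth power of a unit modulo $ab^{k-1}$.

By the Chinese Remainder Theorem there is $w_1$, coprime to $abR'$, such that
\[
w_1^4\equiv R\bmod ab^{k-1},\qquad w_1^4\not\equiv R\bmod p\quad\text{for all primes }p\mid w_0.
\]
The last condition can be met because these primes exceed $5$. We set $c_1=(w_1^4-R)/(ab^{k-1})$.

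If $p\mid w_0$, then $p\nmid c_1$, so $0$ is a simple root of $\Phi$ modulo $p$. If $p\mid w_1$, then $a/b$ is a simple root of $\Phi$ modulo $p$, because $R'$ is the value of $b^k(U\Phi'-\Phi)$ at $a/b$. By Hensel's lemma, all valuations of $u$ are divisible by $n$, and all valuations of $a-bu$ are divisible by $4$. So Proposition \ref{prop:explicit} applies to $K=\Q(u)$.

We control $K$ and $f_t$ through auxiliary primes. Let $\ell\equiv2\bmod n$ be a large prime, so that every element of $\F_\ell$ is an $n$-th power. Call a monic separable polynomial $\overline\Phi\in\F_\ell[U]$ of degree $k$ \emph{admissible} if $\overline\Phi(0)\ne0$ and $b^k\overline\Phi(a/b)$ is a nonzero fourth power. The choices above allow us to give $\Phi$ any admissible reductions at finitely many such primes.

There is an irreducible admissible polynomial, namely the minimal polynomial of $(a-\theta^4)/b$ for a generator $\theta$ of $\F_{\ell^k}^\times$. There is also a totally split one with any prescribed root other than $0$ and $a/b$. So we can ensure that $[K:\Q]=k$. Varying the pattern of inert and split auxiliary primes gives infinitely many fields.

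Finally, $f_t$ has Galois group $S_n$ over $\overline\F_\ell(t)$, since the inertia groups at $0,\infty,1$ contain an $n$-cycle, an $(n-1)$-cycle and a transposition. For large $\ell$, every factorization type therefore occurs for some $t\in\F_\ell\setminus\{0,1\}$. Using one split auxiliary prime for each type, we make the Galois group of $f_t$ over $K$ equal to $S_n$. Moving $x=1$ to infinity puts $C_t$ in the form $y^2=f(x)$, where $f$ has degree $n\ge5$ and Galois group $S_n$. By Zarhin's theorem \cite[Theorem 2.1]{Zarhin}, the Jacobian of such a curve has geometric endomorphism ring $\Z$.
\end{Proof}

\begin{Example}
Take $u=1$ in Proposition \ref{prop:explicit}. For every $g\ge2$, the Jacobian of the curve $C_{b/a}$ over $\Q$ acquires everywhere good reduction over $\Q(\sqrt[4]{b-a})$. For $g=2$ the curve is $y^2=20t(1-x)(x^5-5tx+4t)$ with $t=2^{36}/5^5$, and the field is $\Q(\sqrt[4]{68719473611})$.
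\end{Example}

\section{Final remarks and comments}

(i) Brumer and Kramer \cite{BK} call $(K,S)$ a Schoof pair if only finitely many absolutely simple semistable abelian varieties over $K$ have good reduction outside $S$. The conclusion of Theorem \ref{thm:main} persists over every finite extension of $K$. So no such extension belongs to a Schoof pair, even if one counts only varieties with endomorphism ring $\Z$.

(ii) The field in Theorem \ref{thm:main} is not explicit, and we do not know whether a quadratic field can have the same property. The dimensions obtained all have the form $2^jg_0$. We make no claim that the lower bound is the true order of growth.

(iii) Our results concern abelian varieties. The curves $E_{\psi,s}$ have bad reduction, and so does $C_t$ at the primes dividing $a-bu$. Thus we do not answer the question of \cite{DS} for the curves themselves.

\begin{thebibliography}{99}

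\bibitem{BPR} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. 605 (2013), 93--121.

\bibitem{Beauville} A. Beauville, \emph{Prym varieties and the Schottky problem}, Invent. Math. 41 (1977), 149--196.

\bibitem{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron Models}, Springer, 1990.

\bibitem{BK} A. Brumer and K. Kramer, \emph{Fields with no everywhere good abelian varieties}, arXiv:2603.17708.

\bibitem{Chenal} P. Chenal, \emph{A proper arithmetic surface with infinite \'etale fundamental group}, arXiv:2610.05972.

\bibitem{DS} A. D\k{a}browski and M. Sadek, \emph{Genus two curves with everywhere good reduction over quadratic fields}, arXiv:2109.00616.

\bibitem{Dembele} L. Demb\'el\'e, \emph{On the existence of abelian surfaces with everywhere good reduction}, arXiv:1903.10394.

\bibitem{DK} L. Demb\'el\'e and A. Kumar, \emph{Examples of abelian surfaces with everywhere good reduction}, Math. Ann. 364 (2016), 1365--1392.

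\bibitem{DL} I. Dolgachev and A. Libgober, \emph{On the fundamental group of the complement to a discriminant variety}, Lecture Notes in Math. 862, Springer, 1981, 1--25.

\bibitem{Ershov} M. Ershov, \emph{Golod--Shafarevich groups: a survey}, Internat. J. Algebra Comput. 22 (2012), 1230001.

\bibitem{Ershov2} M. Ershov, \emph{Kazhdan quotients of Golod--Shafarevich groups}, with appendices by A. Jaikin-Zapirain, Proc. London Math. Soc. 102 (2011), 599--636.

\bibitem{Faltings} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983), 349--366.

\bibitem{Fontaine} J.-M. Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. 81 (1985), 515--538.

\bibitem{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental} (SGA 1), Lecture Notes in Math. 224, Springer, 1971.

\bibitem{HMR} F. Hajir, C. Maire and R. Ramakrishna, \emph{Cutting towers of number fields}, arXiv:1901.04354.

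\bibitem{Katz} N. M. Katz, \emph{Twisted $L$-Functions and Monodromy}, Ann. of Math. Studies 150, Princeton, 2002.

\bibitem{KP} T. Keller and C. Pagano, \emph{Golod--Shafarevich for arithmetic surfaces}, arXiv:2610.06461.

\bibitem{LLS} A. Landesman, D. Litt and W. Sawin, \emph{Big monodromy for higher Prym representations}, arXiv:2401.13906.

\bibitem{Liu} Q. Liu, \emph{Stable reduction of finite covers of curves}, Compos. Math. 142 (2006), 101--118.

\bibitem{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 181--194.

\bibitem{Mumford} D. Mumford, \emph{Abelian Varieties}, Oxford University Press, 1970.

\bibitem{Raynaud} M. Raynaud, \emph{$p$-groupes et r\'eduction semi-stable des courbes}, The Grothendieck Festschrift III, Birkh\"auser, 1990, 179--197.

\bibitem{SerreMW} J.-P. Serre, \emph{Lectures on the Mordell--Weil Theorem}, Vieweg, 1989.

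\bibitem{SerreN} J.-P. Serre, \emph{Lectures on $N_X(p)$}, CRC Press, 2012.

\bibitem{Yamamoto} Y. Yamamoto, \emph{On unramified Galois extensions of quadratic number fields}, Osaka J. Math. 7 (1970), 57--76.

\bibitem{Zarhin} Yu. G. Zarhin, \emph{Hyperelliptic Jacobians without complex multiplication}, Math. Res. Lett. 7 (2000), 123--132.

\end{thebibliography}

\end{document}
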